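\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}

\title{Sharp Mixing Thresholds for the Ferromagnetic Ising Model\\ at Fixed Magnetization and in an External Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

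\begin{document}
\maketitle

\begin{abstract}
Kuchukova, Pappik, Perkins, and Yap \cite{KPPY} showed that the Kawasaki dynamics for the ferromagnetic Ising model at magnetization $\eta$ can mix exponentially slowly on graphs of maximum degree $\Delta$ when $|\eta|<\eta_u$. Here $\eta_u$ is the magnetization of the plus phase of the $\Delta$-regular tree at its uniqueness threshold. They proved rapid mixing beyond a second threshold, defined by zero-freeness under pinnings, and left the range in between open. We prove that the mixing time is polynomial for every $|\eta|>\eta_u$, at every temperature and on every graph of maximum degree $\Delta$. Thus $\eta_u$ is the exact worst-case threshold.

The same argument shows that the Glauber dynamics in an external field $h$ mixes in polynomial time on all such graphs whenever $|h|$ exceeds the tree uniqueness threshold $h_u$. This is also sharp. Both results include parameters at which strong spatial mixing fails. We handle the magnetization constraint with the centering-tilt method that Narang, Perkins, Wang, and Wee \cite{NPWW} used for balanced independent sets. We combine it with a new positivity property of arbitrary boundary conditions, which holds throughout $|h|>h_u$.
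\end{abstract}

\tableofcontents

\section{Introduction}

The ferromagnetic Ising model is a basic example in the study of phase transitions and of their effect on Markov chains. Given a graph $G=(V,E)$ on $n$ vertices, an inverse temperature $\beta>0$, and a field $h\in\mathbb R$, it is the probability measure
\[
\mu_h(\sigma)\propto\exp\Bigl(\beta\sum_{uv\in E}\sigma_u\sigma_v+h\sum_{v\in V}\sigma_v\Bigr),\qquad \sigma\in\{\pm1\}^V .
\]
Let $N(\sigma)$ be the number of minus spins. For $\eta\in(-1,1)$, the \emph{fixed-magnetization} model is
\[
\nu=\mu_h(\,\cdot\mid N=k),
\]
where $k$ is an integer with $|k-(1-\eta)n/2|\le1$. It does not depend on $h$.

Each measure has a standard Markov chain. The \emph{Glauber dynamics} for $\mu_h$ resamples the spin of a uniformly random vertex given all other spins. The (global) \emph{Kawasaki dynamics} for $\nu$ picks a uniformly random plus vertex and a uniformly random minus vertex. It moves from $\sigma$ to the configuration $\sigma'$ with these two spins exchanged with probability $\nu(\sigma')/(\nu(\sigma)+\nu(\sigma'))$. The \emph{mixing time} is the number of steps needed to come within total variation distance $1/4$ of stationarity from the worst starting state. We study it on $\cG_\Delta$, the class of graphs of maximum degree at most $\Delta$.

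The relevant thresholds come from the infinite $\Delta$-regular tree. Put
\begin{equation}\label{eq:hu}
\varphi(x):=\artanh(\tanh\beta\,\tanh x),\qquad h_u=h_u(\Delta,\beta):=\max_{x\ge0}\bigl\{(\Delta-1)\varphi(x)-x\bigr\}.
\end{equation}
Then $h_u>0$ exactly when $\beta>\beta_u:=\artanh\frac1{\Delta-1}$. In that case the tree has a unique Gibbs measure if and only if $|h|>h_u$ (see \cite{Georgii}). For $h\ge0$, let $x^+$ be the largest solution of $x=h+(\Delta-1)\varphi(x)$, and let
\[
\eta^+(h):=\tanh\bigl(h+\Delta\varphi(x^+)\bigr),\qquad \eta_c:=\eta^+(0),\qquad \eta_u:=\eta^+(h_u).
\]
Thus $\eta^+(h)$ is the magnetization of the plus phase on the tree. It is increasing and right-continuous in $h$.

Carlson, Davies, Kolla, and Perkins \cite{CDKP} showed that for $\beta>\beta_u$ the computational threshold for sampling from $\nu$ on $\cG_\Delta$ is $\eta_c$. They conjectured that the Kawasaki dynamics mixes rapidly whenever sampling is tractable. Kuchukova, Pappik, Perkins, and Yap \cite{KPPY} confirmed this for $\beta<\beta_u$ and refuted it for $\beta>\beta_u$: for every $|\eta|<\eta_u$, they found graphs in $\cG_\Delta$ with mixing time $e^{\Omega(n)}$. They also proved polynomial mixing for $|\eta|>\eta_a$, where $\eta_a\ge\eta_u$ is defined by zero-freeness of pinned partition functions. This left open whether $\eta_u$ is the true threshold. Our first result shows that it is.

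\begin{theorem}\label{thm:kawasaki}
Fix $\Delta\ge3$, $\beta>0$, and $\eta$ with $\eta_u<|\eta|<1$. There is $C=C(\Delta,\beta,\eta)$ such that the Kawasaki dynamics has mixing time $O(n^C)$ on every $n$-vertex graph $G\in\cG_\Delta$.
\end{theorem}

The unconstrained model has a similar gap. Mossel and Sly \cite{MS13} proved rapid mixing of the Glauber dynamics on $\cG_\Delta$ for $\beta<\beta_u$ and all fields. For $\beta>\beta_u$, the threshold on \emph{random} regular graphs is $h_u$: mixing is fast above it \cite{CHK} and exponentially slow below it \cite{KPPY}. For general graphs, the rapid mixing criteria we know of, such as those in \cite{CLV20}, require estimates that hold under every pinning. Other algorithms sample from $\mu_h$ for every $h$ \cite{JS,FGW,CZ}, but they do not bound the mixing time of the Glauber dynamics.

\begin{theorem}\label{thm:glauber}
Fix $\Delta\ge3$, $\beta>0$, and $h$ with $|h|>h_u$. There is $C=C(\Delta,\beta,h)$ such that the Glauber dynamics has mixing time $O(n^C)$ on every $n$-vertex graph $G\in\cG_\Delta$.
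\end{theorem}

On a $\Delta$-regular graph, every ferromagnetic two-spin system with positive weights is an Ising model in a uniform field. So Theorem~\ref{thm:glauber} applies to these systems as well.

The obstacle in both theorems is that, for ferromagnets, tree uniqueness does not imply strong spatial mixing, as Guo and Lu \cite{GL} observed. For an example in our range, take $\Delta$ large, $\tanh\beta=1/(\Delta-3)$, and $h=\beta$. Since $\varphi(x)\le\beta\tanh x$ for $x\ge0$, we have $h_u=O(\Delta^{-3/2})<h$. Now attach a leaf to each vertex of a $(\Delta-1)$-regular graph and pin all leaves to minus. The field cancels, and what remains is a zero-field model in its non-uniqueness regime. An argument that controls all pinnings therefore cannot reach $h_u$.

\subsection{Overview of the techniques}

\subsubsection{Spatial mixing above $h_u$}

We first show that uniqueness on the tree transfers to every graph in a weak form.

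\begin{theorem*}[Informal version of Theorem~\ref{thm:wsm}]
Let $h>h_u$. At a bounded distance from an arbitrary boundary condition, a set of spins is at least as likely to be all plus as it is under the free boundary condition. Consequently, the influence of the boundary decays exponentially on every $G\in\cG_\Delta$.
\end{theorem*}

The proof expands the measure around a fixed point of belief propagation \cite{CC}. Sudderth, Wainwright, and Willsky \cite{SWW} noticed that this expansion has nonnegative terms when all beliefs have the same sign. We force this sign condition by truncating the beliefs at zero. The hypothesis $h>h_u$ makes the truncated beliefs reach zero within a bounded distance of the boundary, and from there on Griffiths' inequality applies.

\subsubsection{The magnetization constraint}

Narang, Perkins, Wang, and Wee \cite{NPWW} sample balanced independent sets using an exponential tilt that leaves the constrained measure unchanged. They show that the tilt which centers the constraint lies in a compact window where the partition function is zero-free. A local central limit theorem then gives the constraint probability $\Omega(n^{-1/2})$. Earlier forms of this method appear in \cite{DP,CDKP,JPSS}.

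We use the method twice, as a tool of analysis. The first use is along a localization process in the sense of Chen and Eldan \cite{CE}. The process gradually reveals the bonds of the Edwards--Sokal coupling \cite{ES}, in the spirit of the field dynamics of \cite{CZ}. We choose a new centering tilt for each intermediate measure. If the tilted field is positive, then conditioning on $N=k$ costs only a factor $O(\log n)$ in the covariance bound, and hence a polynomial factor overall. At the end of the process the spins are constant on clusters, and clusters of size $O(\log n)$ can be flipped by local moves at polynomial cost.

Two things can go wrong: the centering tilt may leave its window, and a large cluster may survive. It is not enough to show that these events are rare. That would give only a weak Poincar\'e inequality (cf.~\cite{HMRW}), which does not exclude metastability. We show that the events stay rare under the weight $f^2$, for every $f$ with small Dirichlet form. This is the second use of the centering tilt, now on sets of $O(\log n)$ vertices. It gives a quantitative relative of the one-block estimate of \cite{GPV}, which reduces both questions to the spatial mixing theorem.

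\subsection{Optimal mixing and future directions}

Our exponents depend on the parameters, and we do not treat $|\eta|=\eta_u$ or $|h|=h_u$. For independent sets of a given size, optimal mixing is known throughout the tractable range \cite{JMPV}. This suggests the following question.

\begin{problem}
Are the mixing times in Theorems~\ref{thm:kawasaki} and~\ref{thm:glauber} $O(n\log n)$?
\end{problem}

\subsection{Organization}

Section~\ref{sec:wsm} proves the zero-freeness and spatial mixing estimates. Section~\ref{sec:kawasaki} proves Theorem~\ref{thm:kawasaki}. Section~\ref{sec:glauber} obtains Theorem~\ref{thm:glauber} from a simpler version of the same argument.

\section{\texorpdfstring{Spatial mixing when $h>h_u$}{Spatial mixing above the uniqueness field}}\label{sec:wsm}

Fix $\Delta\ge3$, $\beta>0$, and $G\in\cG_\Delta$. A \emph{$z_0$-model} on $G$, for $0<z_0<1$, has parameters $b_e\in[0,1]$ and $z_v\in[0,z_0]$. It gives $\sigma$ probability proportional to
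\[
\prod_{v:\,\sigma_v=-1}z_v\prod_{uv\in E:\,\sigma_u\ne\sigma_v}b_{uv}.
\]
We write $Z$ for the sum of these weights. The measure $\mu_h$ has $b_e=e^{-2\beta}$ and $z_v=e^{-2h}$. Setting $b_e=1$ deletes an edge, $b_e=0$ contracts it, and $z_v=0$ pins a vertex to plus.

For a measure $\pi$ and $\Lambda\subseteq V$, let $\pi^\tau_\Lambda$ be $\pi$ conditioned on the configuration $\tau$ on $V\setminus\Lambda$. Let $A^+$ be the event that all spins in $A$ are plus. The \emph{depth} of $v\in\Lambda$ is $\dist(v,V\setminus\Lambda)$, which may be infinite.

\begin{theorem}\label{thm:wsm}
For every $h_0>h_u$ there is $R_0$ such that the following holds for all $h\ge h_0$, $\Lambda$, and $\tau$. Let $I$ be the set of vertices of depth at least $R_0$. Let $\pi$ be obtained from $\mu_h$ by giving the edges inside $I$ arbitrary parameters $b_e\in[0,1]$. Let $\pi^{\mathrm{free}}$ be obtained from $\pi$ by deleting all other edges.
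\begin{enumerate}[(i)]
\item For every $A\subseteq I$, we have $\pi_\Lambda^\tau(A^+)\ge\pi^{\mathrm{free}}(A^+)$.
\item If all vertices of $A$ have depth at least $R_0+R+1$, then $|\pi^\tau_\Lambda(A^+)-\pi(A^+)|\le2|A|e^{-2hR}$.
\end{enumerate}
\end{theorem}

By inclusion--exclusion, part (ii) controls the whole marginal on any set of bounded size.

\subsection{Preliminaries}

We use the following standard properties of ferromagnets (see \cite[Chapter 3]{FV}). They extend to $b_e=0$ and $z_v=0$ by continuity.
\begin{itemize}
\item (FKG) Increasing events are positively correlated. Their probabilities increase with the fields and with the boundary condition.
\item (Griffiths) If all fields are nonnegative, then the products $\sigma_A=\prod_{v\in A}\sigma_v$ satisfy $\E\sigma_A\ge0$ and $\E\sigma_A\sigma_B\ge\E\sigma_A\,\E\sigma_B$. In particular, deleting edges cannot increase $\E\sigma_A$.
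\end{itemize}
Let $J:=E\cup V$, and define the indicators
\[
Y_{uv}:=\1\{\sigma_u=\sigma_v\}\quad(uv\in E),\qquad Y_v:=\1\{\sigma_v=+1\}\quad(v\in V).
\]
By Griffiths' inequality, each $Y_j$ has mean at least $1/2$ in every $z_0$-model.

\subsection{Zero-freeness of the tilted partition function}

The two lemmas here follow known arguments. The first combines Asano--Ruelle contraction \cite{Ruelle} with the passage from zero-freeness to covariance bounds in \cite{AASV,CLV21}. For the second, compare \cite{Regts}.

\begin{lemma}\label{lem:mgf}
There are $c,C>0$, depending only on $\Delta$ and $z_0$, such that in every $z_0$-model the covariance matrix of $(Y_j)_{j\in J}$ has operator norm at most $C$, and
\[
\E\exp\Bigl(\sum_ja_j(Y_j-\E Y_j)\Bigr)\le e^{C\|a\|_2^2}\qquad\text{for all }a\in\mathbb R^J\text{ with }\|a\|_\infty\le c.
\]
\end{lemma}

\begin{proof}
Choose $r<1$ with $r^{\Delta+1}>z_0$. For $b\in[0,1]$ we have $|1+bx|^2-|b+x|^2=(1-b^2)(1-|x|^2)$. Hence $1+b(x+y)+xy\ne0$ when $|x|,|y|\le r$. By compactness, this persists for $b$ in a complex neighborhood of $[0,1]$.

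If $A+Bx+B'y+Dxy\ne0$ for $|x|\le r_1$ and $|y|\le r_2$, then $A+Dz\ne0$ for $|z|\le r_1r_2$. Indeed, substituting $(x,y)=(r_1u,r_2u)$ and considering the product of the roots gives $|A|>|D|r_1r_2$. Starting from
\[
\prod_v(1+x_v)\prod_{e=uv}\bigl(1+b_e(x_{e,u}+x_{e,v})+x_{e,u}x_{e,v}\bigr),
\]
we merge in this way all the variables at each vertex, and obtain $Z$. So $Z\neq0$ whenever all $|z_v|\le r^{\Delta+1}$ and all $b_e$ lie in the neighborhood above. For $b_e\in[0,1]$, letting $r\to1$ gives the Lee--Yang theorem: $Z\ne0$ if all $|z_v|<1$.

Let $Z(a)$ be the partition function after multiplying the $j$-th parameter by $e^{-a_j}$. For some $c\in(0,1/4)$, it has no zeros with $a\in\mathbb C^J$ and $\|a\|_\infty\le4c$. It is affine in $y=e^{-a_j}$, so $\partial_j\log Z(a)$ is either zero or $-y/(y-y_0)$, where $y_0$ is the root. Thus $\partial_j\log Z$ is uniformly bounded on $\|a\|_\infty\le2c$.

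For real $a$ with $\|a\|_\infty\le c$, apply Cauchy's estimate to $u\mapsto\partial_j\log Z(a+us)$, with $s\in\{\pm1\}^J$. A suitable choice of $s$ gives $\sum_i|\partial_i\partial_j\log Z(a)|\le C$. So the Hessian of $\log Z$ has norm at most $C$ on this cube. At $a=0$ the Hessian is the covariance matrix, and Taylor's theorem gives the second claim.
\end{proof}

\begin{lemma}\label{lem:local}
Suppose two $z_0$-models have the same parameters at all vertices within distance $R$ of a set $A$, and on all edges incident to those vertices. Then their probabilities of $A^+$ differ by at most $2|A|z_0^R$.
\end{lemma}

\begin{proof}
Conditioning on a plus spin gives another $z_0$-model. By the chain rule, it therefore suffices to treat $A=\{o\}$.

Multiply every $z_v$ by $\zeta$, and let $\rho(\zeta)$ be the ratio of the total weights of $\{\sigma_o=-1\}$ and $\{\sigma_o=+1\}$. Since $Z$ is affine in $z_o$, the Lee--Yang theorem shows that $\rho$ is analytic with $|\rho|\le1$ on $|\zeta|<1/z_0$.

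If the variables $z_v$ outside a set $U$ are set to zero, then $Z$ factors over the components of $G[U]$. So every monomial in the power series of $\log Z$ has connected support, and its coefficient depends only on the edges incident to that support. Since $\rho/(1+\rho)=z_o\,\partial_{z_o}\log Z$, the Taylor coefficients of $\rho$ up to order $R$ agree in the two models. By the Schwarz lemma, the two values of $\rho(1)$ differ by at most $2z_0^R$. The same bound follows for $1/(1+\rho(1))$.
\end{proof}

\subsection{Positivity at bounded depth}

The next lemma is where the value of $h_u$ enters the proof.

\begin{lemma}\label{lem:positive}
Let $h\ge h_0>h_u$ and $R_0:=2+\lceil(\Delta+1)\beta/(h_0-h_u)\rceil$. Let $I$ be the set of vertices of $\Lambda$ of depth at least $R_0$. For every $\tau$, the marginal of $(\mu_h)^\tau_\Lambda$ on $I$ is proportional to
\[
P(\sigma)\exp\Bigl(\beta\sum_{uv\in E(G[I])}\sigma_u\sigma_v+h\sum_{v\in I}\sigma_v\Bigr),
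\]
where $P=\sum_{B\subseteq I}c_B\sigma_B$ and all $c_B\ge0$.
\end{lemma}

\begin{proof}
\emph{Truncated messages.} Introduce a real variable $x_{v\to u}$ for each oriented edge inside $\Lambda$. For $v\in\Lambda$ put
\[
H_v:=h+\beta\sum_{w\sim v,\,w\notin\Lambda}\tau_w+\sum_{w\sim v,\,w\in\Lambda}\varphi(x_{w\to v}),\qquad B_v:=\min\{H_v,0\}.
\]
Since $|\varphi|\le\beta$, Brouwer's theorem gives a solution of
\begin{equation}\label{eq:bp}
x_{v\to u}=B_v-\varphi(x_{u\to v})
\end{equation}
with all $|x_{v\to u}|\le(\Delta+1)\beta$.

Let $y_j\ge0$ be the least number such that $x_{v\to u}\ge-y_j$ whenever $v$ has depth at least $j$. Suppose $v$ has depth at least $j+1\ge2$. Then all its neighbors lie in $\Lambda$ and have depth at least $j$. If $H_v\le0$, then by \eqref{eq:hu},
\[
x_{v\to u}=h+\sum_{w\sim v,\,w\ne u}\varphi(x_{w\to v})\ge h-(\Delta-1)\varphi(y_j)\ge(h-h_u)-y_j.
\]
If $H_v>0$, then $x_{v\to u}=-\varphi(x_{u\to v})$, while $x_{u\to v}\le-\varphi(x_{v\to u})$. As $\varphi$ is odd and increasing, we get $x_{v\to u}\ge\varphi(\varphi(x_{v\to u}))$. This forces $x_{v\to u}\ge0$, because $|\varphi(x)|<|x|$ for $x\ne0$.

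Hence $y_{j+1}\le\max\{0,\,y_j-(h_0-h_u)\}$, and so $y_{R_0-1}=0$. For $v\in I$ it follows that $H_v\ge h$ and $B_v=0$. On an edge inside $I$ both messages are nonnegative, so by \eqref{eq:bp} both vanish.

\emph{The expansion.} Let $p_v(\sigma_v)\propto e^{B_v\sigma_v}$ be a probability distribution. Write $m_v\le0$ for its mean, and put $\xi_v:=\sigma_v-m_v$. The weight of a configuration on $\Lambda$ is proportional to
\[
\prod_{v\in\Lambda}p_v(\sigma_v)\,e^{(H_v-B_v)\sigma_v}\prod_{uv\in E(G[\Lambda])}\psi_{uv},\qquad
\psi_{uv}:=e^{\beta\sigma_u\sigma_v-\varphi(x_{v\to u})\sigma_u-\varphi(x_{u\to v})\sigma_v}.
\]
We make three observations.
\begin{enumerate}[(a)]
\item By \eqref{eq:bp} and the identity $\cosh(x+\beta\sigma_v)\propto e^{\varphi(x)\sigma_v}$, averaging $\psi_{uv}$ over $\sigma_u\sim p_u$ gives a constant. The same holds with $u$ and $v$ exchanged. So $\psi_{uv}$ is a positive multiple of $1+\kappa_{uv}\xi_u\xi_v$. The two-spin measure proportional to $p_up_v\psi_{uv}$ is ferromagnetic, so its covariance is nonnegative, and thus $\kappa_{uv}\ge0$.
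\item For $a\ge0$, we have $e^{a\sigma_v}=(\cosh a+m_v\sinh a)+\xi_v\sinh a$, and both coefficients are nonnegative.
\item For $d\ge1$, since $m_v\le0$,
\[
\E_{p_v}\xi_v^d=\tfrac12(1-m_v^2)\bigl[(1-m_v)^{d-1}+(-1)^d(1+m_v)^{d-1}\bigr]\ge0.
\]
\end{enumerate}
For $v\in I$, the distribution $p_v$ is uniform and $\xi_v=\sigma_v$. For an edge inside $I$, we have $\psi_{uv}=e^{\beta\sigma_u\sigma_v}$. Set aside these edge factors, and a factor $e^{h\sigma_v}$ for each $v\in I$. By (a) and (b), what remains is $\prod_vp_v$ times a polynomial in the $\xi_v$ with nonnegative coefficients. By (c), summing over the spins in $\Lambda\setminus I$ leaves a polynomial in $(\sigma_v)_{v\in I}$ with nonnegative coefficients.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:wsm}}

\begin{proof}[Proof of Theorem~\ref{thm:wsm}]
Changing the edges inside $I$ does not affect the polynomial $P$ of Lemma~\ref{lem:positive}. The indicator of $A^+$ is a nonnegative combination of products $\sigma_B$. So Griffiths' inequality gives
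\[
\pi^\tau_\Lambda(A^+)=\frac{\pi^{\mathrm{free}}(P\,\1_{A^+})}{\pi^{\mathrm{free}}(P)}\ge\pi^{\mathrm{free}}(A^+),
\]
which is (i). By FKG we also have $\pi^\tau_\Lambda(A^+)\le\pi^+_\Lambda(A^+)$. Both $\pi^{\mathrm{free}}$ and $\pi^+_\Lambda$ are $e^{-2h}$-models. Under the hypothesis of (ii), each agrees with $\pi$ near $A$ as Lemma~\ref{lem:local} requires. This proves (ii).
\end{proof}

\section{\texorpdfstring{Kawasaki dynamics when $|\eta|>\eta_u$}{Kawasaki dynamics above the threshold}}\label{sec:kawasaki}

By spin-flip symmetry we may assume $\eta_u<\eta<1$. We also assume that $n$ is large. The constants $c,C>0$ depend only on $\Delta,\beta,\eta$ and may change from line to line. Dependence on a further parameter is shown by a subscript, as in $C_A$.

Let $\Omega:=\{\sigma:N(\sigma)=k\}$. For $f:\Omega\to\mathbb R$ define
\[
\Gamma(\sigma):=\sum_{\sigma'\sim\sigma}\bigl(f(\sigma)-f(\sigma')\bigr)^2,\qquad \cE(f):=\nu(\Gamma),
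\]
where $\sigma'\sim\sigma$ means that the two configurations differ by one exchange.

\begin{proposition}\label{prop:poincare}
For every $f:\Omega\to\mathbb R$, we have $\Var_\nu f\le n^C\cE(f)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:kawasaki}]
Each exchange has transition probability at least $c/n^2$, and the chain stays put with probability at least $c$. By Proposition~\ref{prop:poincare}, the absolute spectral gap is at least $n^{-C}$. Since $\min_\Omega\nu\ge e^{-Cn}$, the mixing time is polynomial.
\end{proof}

The rest of this section proves Proposition~\ref{prop:poincare}.

\subsection{Preliminaries}

We use three known results.

\begin{fact}[\cite{CDKP}]\label{fact:extremal}
For $G\in\cG_\Delta$ and $h\ge0$, we have $\frac1n\sum_v\mu_h(\sigma_v)\le\eta^+(h)$.
\end{fact}

\begin{fact}[Local central limit theorem; see \cite{DM}]\label{fact:lclt}
Fix $M\ge1$. Let $S$ be a sum of $m$ independent random variables with values in $\{0,1,\dots,M\}$, each taking both values $0$ and $1$ with probability at least $1/M$. If $m$ is large in terms of $M$, then $\Pr(S=\ell)\ge c_M/\sqrt m$ for every integer $\ell$ with $|\ell-\E S|\le M\sqrt m$.
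\end{fact}

\begin{fact}[Balanced almost uniform permutations \cite{MS04}]\label{fact:perm}
There is an absolute constant $C_0$ with the following property. Suppose $w_1,\dots,w_m\in[-s,s]$ sum to zero. Then there is a random ordering of $\{1,\dots,m\}$ in which all partial sums of the weights lie in $[-C_0s,C_0s]$, and in which each set $U$ is an initial segment with probability at most $C_0m^{C_0}/\binom m{|U|}$.
\end{fact}

\paragraph{The centering field.}
From now on, $h$ is the unique field with $\mu_h(N)=k$, and $\mu:=\mu_h$. This field is positive because $\eta>0$. Choose $h_1>h_u$ with $\eta^+(h_1)<\eta$, and $h_2$ with $\tanh h_2>\eta$. Fact~\ref{fact:extremal} and the Griffiths bound $\mu_h(\sigma_v)\ge\tanh h$ give
\[
h_u<h_1\le h\le h_2 .
\]
Write $\alpha_v:=\mu(\sigma_v=-1)$. Then $\sum_v\alpha_v=k$, and all $\alpha_v$ lie in $[c_0,1-c_0]$ for a constant $c_0>0$.

\paragraph{The revealing process.}
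Give each $j\in J$ an exponential clock $T_j$ of rate $r_j$, where $r_e=2\beta$ for edges and $r_v=h$ for vertices. The clocks are independent of each other and of $\sigma$. For $t\in[0,1]$ let
\[
\omega_t:=\{j\in J:\ Y_j(\sigma)=1,\ T_j\le t\}.
\]
Then
\begin{equation}\label{eq:likelihood}
\Pr(\omega_t=\omega\mid\sigma)=\prod_{j\in\omega}Y_j\,(1-e^{-r_jt})\prod_{j\notin\omega}e^{-r_jtY_j}.
\end{equation}
So if $\sigma\sim\mu$, its law $\mu_{t,\omega}$ given $\omega_t=\omega$ has parameters $b_e=0$ and $z_v=0$ on $\omega$, and
\[
b_e=e^{-2\beta(1-t)},\qquad z_v=e^{-h(2-t)}\qquad\text{outside }\omega .
\]
If instead $\sigma\sim\nu$, its conditional law is $\nu_{t,\omega}:=\mu_{t,\omega}(\,\cdot\mid N=k)$.

Define the tilted measure $\mu^\theta_{t,\omega}\propto e^{\theta N}\mu_{t,\omega}$. Conditioning it on $N=k$ gives $\nu_{t,\omega}$ for every $\theta$. For $|\theta|\le h_1/2$, it is a $z_0$-model with $z_0:=e^{-h_1/2}$.

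\begin{definition}
The pair $(t,\omega)$ is \emph{centered} if $\mu^\theta_{t,\omega}(N=k)\ge1/n$ for some $|\theta|\le h_1/2$. A \emph{cluster} of $\omega$ is a component of the graph $(V,\omega\cap E)$. A cluster is \emph{free} if it contains no vertex of $\omega\cap V$.
\end{definition}

The two exceptional events are measured by
\[
q_t(\sigma):=\Pr\bigl((t,\omega_t)\text{ is not centered}\mid\sigma\bigr),\qquad
g_s(\sigma):=\Pr\bigl(\omega_1\text{ has a free cluster of size}\ge s\mid\sigma\bigr).
\]

\subsection{A local equivalence of ensembles}

Let $|U|\le K\log n$, and let $\E_U$ denote conditional expectation under $\nu$ given the spins outside $U$. Each conditional state space has at most $2^{|U|}$ states. Any two of them are joined by at most $|U|$ exchanges, and their probabilities differ by a factor of at most $e^{C|U|}$. Hence $\nu((f-\E_Uf)^2)\le n^{C_K}\cE(f)$. Since $f^2\le2(\E_Uf)^2+2(f-\E_Uf)^2$, every $q:\Omega\to[0,1]$ satisfies
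\begin{equation}\label{eq:block}
\nu(f^2q)\le2\,\|\E_Uq\|_\infty\,\nu(f^2)+n^{C_K}\cE(f).
\end{equation}
The operator $\E_U$ fixes the number of minus spins in $U$. The next lemma removes this constraint.

\begin{lemma}\label{lem:ensembles}
Fix $K,A\ge1$. Let $|\Lambda|\le K\log n$, let $q:\{\pm1\}^\Lambda\to[0,1]$, and put $\bar q:=\max_\tau\mu^\tau_\Lambda(q)$. Then for every $f$,
\[
\nu(f^2q)\le\bigl(n\bar q+n^{-A}\bigr)\nu(f^2)+n^{C_{K,A}}\cE(f).
\]
\end{lemma}

\begin{proof}
We resample $\Lambda$ together with $O(\log n)$ random balls. The balls supply spins to $\Lambda$, and their centers detect a wrong field.

\emph{Detecting the field.} Put $\delta:=\min\{1/(8K),(h_1-h_u)/2\}$. By FKG,
\[
\frac{d}{dh'}\mu_{h'}(\sigma_v=-1)\le-2\Var_{\mu_{h'}}(Y_v).
\]
So there is $a\in(0,c_0)$, depending on $\delta$, such that for all $v$,
\[
\mu_{h-\delta}(\sigma_v=-1)\ge\alpha_v+a,\qquad \mu_{h+\delta}(\sigma_v=-1)\le\alpha_v-a .
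\]
Apply Theorem~\ref{thm:wsm}(ii) at the fields $h\pm\delta$, and then use monotonicity in the field. This gives a constant $R$ such that, for the ball $B$ of radius $R$ around any $v$ and for any $\tau$,
\begin{equation}\label{eq:detect}
(\mu_{h'})^\tau_B(\sigma_v=-1)-\alpha_v\ \begin{cases}\ge3a/4&\text{if }h'\le h-\delta,\\ \le-3a/4&\text{if }h'\ge h+\delta.\end{cases}
\end{equation}

Let $m:=\lceil K'\log n\rceil$, where the large constant $K'$ is chosen last. Pick $v_1,\dots,v_m\in V$ independently and uniformly. Call the choice \emph{admissible} if $\Lambda$ and the $m$ balls of radius $R$ around the $v_i$ are at pairwise distance at least $2$. This fails with probability $o(1)$. Let $\mathcal M$ be the event
\[
\Bigl|\sum_{i=1}^m\bigl(\1\{\sigma_{v_i}=-1\}-\alpha_{v_i}\bigr)\Bigr|\le am/4 .
\]
For each fixed $\sigma\in\Omega$ the summands have mean zero, because $N(\sigma)=\sum_v\alpha_v$. By Chebyshev's inequality,
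\begin{equation}\label{eq:average}
q(\sigma)\le2\,\E_{v_1,\dots,v_m}\bigl[\1_{\mathrm{admissible}}\;q(\sigma)\1_{\mathcal M}(\sigma)\bigr]\qquad\text{for all }\sigma\in\Omega.
\end{equation}

\emph{Centering the local constraint.} Fix an admissible choice. Let $W$ be the union of the balls, and let $U:=\Lambda\cup W$. Write $N_U$ and $N_W$ for the numbers of minus spins in these sets. Fix the spins outside $U$, which determines $N_U=j$.

We may assume that $\mathcal M$ has positive conditional probability. On $\mathcal M$, the centers include at least $c_0m/2$ spins of each sign. Take $K'$ so large that $|\Lambda|\le c_0m/4$. Then every integer $\ell\in[j-|\Lambda|,j]$ lies in $[c_0m/4,\,|W|-c_0m/4]$.

Let $P_{h'}$ be the unconstrained Ising measure on $U$ with field $h'$ and the given boundary spins. It is a product over $\Lambda$ and the balls. For $\ell$ as above, let $h(\ell)$ be the field at which $N_W$ has mean $\ell$. Since $|W|\le C_Rm$, we have $|h(\ell)|\le C_R$. On this range of fields, $N_W$ has variance at least $c_Rm$. Therefore $d:=h(j)-h(\ell)$ satisfies $|d|\le C_R|\Lambda|/m$. Fact~\ref{fact:lclt} and Hoeffding's lemma give
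\[
P_{h(j)}(N_W=\ell)=\frac{P_{h(\ell)}(N_W=\ell)}{\E_{h(\ell)}\,e^{-2d(N_W-\ell)}}\ge\frac{c_R}{\sqrt m}\,e^{-C_R|\Lambda|^2/m}\ge n^{-1/4},
\]
if $K'$ is large. Averaging over the spins in $\Lambda$ gives $P_{h(j)}(N_U=j)\ge n^{-1/4}$. Hence
\[
\E_U[q\1_{\mathcal M}]\le n^{1/4}\,P_{h(j)}(q\1_{\mathcal M}).
\]

If $|h(j)-h|\le\delta$, then $P_{h(j)}(q)\le e^{2\delta|\Lambda|}\bar q\le n^{1/4}\bar q$. Otherwise, \eqref{eq:detect} and Hoeffding's inequality give $P_{h(j)}(\mathcal M)\le e^{-a^2m/2}\le n^{-A-2}$, if $K'$ is large. In both cases $\E_U[q\1_{\mathcal M}]\le n^{1/2}\bar q+n^{-A-1}$. Now apply \eqref{eq:block} to $q\1_{\mathcal M}$, and average using \eqref{eq:average}.
\end{proof}

\subsection{The two exceptional events}

\begin{lemma}\label{lem:centered}
For every fixed $A\ge1$, every $t\in[0,1]$, and every $f$,
\[
\nu(f^2q_t)\le n^{-A}\nu(f^2)+n^{C_A}\cE(f).
\]
\end{lemma}

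\begin{proof}
\emph{A sufficient condition for being centered.} Fix an independent set of at least $n/(\Delta+1)$ vertices. Let $U$ consist of those of its vertices whose own clock and incident edge clocks all exceed $1$. By Chernoff's bound, $|U|\ge cn$ except with probability $e^{-cn}$, whatever $\sigma$ is.

Suppose that $|U|\ge cn$, and write $\omega=\omega_t$. Under $\mu^\theta_{t,\omega}$ with $|\theta|\le h_1/2$, the spins in $U$ are independent given the others, and each takes both values with probability at least $c$. With Lemma~\ref{lem:mgf}, this gives
\[
cn\le\Var_{\mu^\theta_{t,\omega}}N=\frac{d}{d\theta}\mu^\theta_{t,\omega}(N)\le Cn.
\]
So there is a constant $\epsilon>0$ with the following property. If
\begin{equation}\label{eq:near}
|\mu_{t,\omega}(N)-k|\le\epsilon n,
\end{equation}
then $\mu^\theta_{t,\omega}(N)=k$ for some $|\theta|\le h_1/2$. For this $\theta$, the conditional mean of $N$ given the spins outside $U$ is within $C\sqrt n$ of $k$ with probability at least $1/2$, by Chebyshev's inequality. Fact~\ref{fact:lclt} then gives $\mu^\theta_{t,\omega}(N=k)\ge c/\sqrt n$, so $(t,\omega)$ is centered.

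\emph{A local test for \eqref{eq:near}.} Let $J_v$ consist of the vertices within distance $R$ of $v$ and their incident edges. Put $X_v(\omega):=\mu_{t,\,\omega\cap J_v}(\sigma_v=-1)$. By Lemma~\ref{lem:local}, we can fix $R$ so that
\[
|X_v(\omega)-\mu_{t,\omega}(\sigma_v=-1)|\le\epsilon/4\qquad\text{for all }v,t,\omega.
\]
Let $\bar X_v$ be the mean of $X_v(\omega_t)$ when $\sigma\sim\mu$. Then $|\bar X_v-\alpha_v|\le\epsilon/4$. So if \eqref{eq:near} fails, then $|\sum_v(X_v(\omega)-\bar X_v)|\ge\epsilon n/2$.

The variable $X_v(\omega_t)$ depends only on the clocks in $J_v$ and the spins within distance $R+1$ of $v$. By Theorem~\ref{thm:wsm}(ii), there is a constant $R'>R$ such that its mean is within $\epsilon/8$ of $\bar X_v$ under every boundary condition outside the ball of radius $R'$ around $v$.

Pick $m:=\lceil K\log n\rceil$ vertices $v_1,\dots,v_m$ independently and uniformly. Call them admissible if their balls of radius $R'$ are at pairwise distance at least $2$. Let $\Lambda$ be the union of these balls, and put
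\[
q(\sigma):=\Pr\Bigl(\Bigl|\sum_{i=1}^m\bigl(X_{v_i}(\omega_t)-\bar X_{v_i}\bigr)\Bigr|\ge\epsilon m/4\ \Big|\ \sigma\Bigr).
\]
For a fixed $\omega$ violating \eqref{eq:near}, the random vertices are admissible and satisfy this inequality with probability at least $1/2$. Therefore
\[
q_t\le e^{-cn}+2\,\E_{v_1,\dots,v_m}[\1_{\mathrm{admissible}}\;q].
\]
For an admissible choice, the variables $X_{v_i}(\omega_t)\in[0,1]$ are independent when $\sigma\sim\mu^\tau_\Lambda$. Hoeffding's inequality gives $\bar q\le2e^{-\epsilon^2m/32}\le n^{-A-2}$ if $K$ is large. Lemma~\ref{lem:ensembles}, with $A+1$ in place of $A$, completes the proof.
\end{proof}

\begin{lemma}\label{lem:clusters}
Fix $A\ge1$, and let $s:=\lceil2(A+3)h_1^{-1}\log n\rceil$. For every $f$,
\[
\nu(f^2g_s)\le n^{-A}\nu(f^2)+n^{C_A}\cE(f).
\]
\end{lemma}

\begin{proof}
Call an edge \emph{open} if it lies in $\omega_1$, and \emph{closed} otherwise. Given $\sigma$, each edge with equal spins is open independently with probability $p:=1-e^{-2\beta}$.

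Fix an order of the edges, and explore the cluster of a root $o$ as follows. Start from $S=\{o\}$. Repeatedly examine the first unexamined edge leaving $S$, and add its other endpoint to $S$ if the edge is open. Stop when $|S|=s$ or when no such edge remains. A \emph{transcript} $\cT$ is the record of a run that reaches $|S|=s$. A run examines at most $\Delta s$ edges, so there are at most $n2^{\Delta s}$ transcripts in total. Transcripts with the same root are disjoint events. We have $g_s\le\sum_\cT q_\cT$, where
\[
q_\cT(\sigma):=\Pr(\cT\text{ occurs and }S\cap\omega_1=\varnothing\mid\sigma).
\]

Fix $\cT$, and let $\Lambda$ be the set of vertices within distance $R_0+R+2$ of $S$. Here $R_0$ comes from Theorem~\ref{thm:wsm} with $h_0=h_1$, and $R$ is a constant chosen below. We compare the probabilities of $\cT$ when $\sigma\sim\mu^\tau_\Lambda$ and when $\sigma\sim\mu$.

By \eqref{eq:likelihood}, conditioning on an initial part of $\cT$ contracts its open edges and deletes its closed edges. Theorem~\ref{thm:wsm} permits these changes. The next edge $uv$ is open with probability
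\[
p\,\Pr(\sigma_u=\sigma_v)=p\bigl[1-\Pr(\{u\}^+)-\Pr(\{v\}^+)+2\Pr(\{u,v\}^+)\bigr].
\]
By Theorem~\ref{thm:wsm}(ii), this quantity differs by at most $12e^{-2hR}$ between the two laws. Under $\mu$, each outcome of the step has probability at least $\min\{p/2,1-p\}$. So for a large constant $R$, the ratio of the two step probabilities is at most $e^{h/(2\Delta)}$. Multiplying over the steps,
\[
{\Pr}_{\mu^\tau_\Lambda}(\cT)\le e^{hs/2}\,{\Pr}_\mu(\cT).
\]

Given $\cT$, the spins on $S$ are equal. By Theorem~\ref{thm:wsm}(i), the probability that they are minus under $\mu^\tau_\Lambda$ is at most the corresponding probability in the free model. By Griffiths' inequality, it is then at most its value when $S$ is isolated, which is less than $e^{-2hs}$. If the spins on $S$ are plus, then $S\cap\omega_1=\varnothing$ with probability $e^{-hs}$. Therefore
\[
\bar q_\cT\le2e^{-hs/2}\,{\Pr}_\mu(\cT),\qquad\text{and so}\qquad\sum_\cT\bar q_\cT\le2ne^{-hs/2}\le2n^{-A-2}.
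\]
Each $\Lambda$ has at most $C_A\log n$ vertices. Apply Lemma~\ref{lem:ensembles} to every $q_\cT$, with an exponent $A'$ for which $n2^{\Delta s}n^{-A'}\le n^{-A-1}$, and sum over $\cT$.
\end{proof}

\subsection{Decay of variance along the process}

From here on, $\omega_t$ is generated from $\sigma\sim\nu$. Put $\mathcal V(t):=\E\Var_{\nu_{t,\omega_t}}f$, so that $\mathcal V(0)=\Var_\nu f$.

\begin{lemma}\label{lem:decay}
There is a constant $C_1$ such that, for every $f$,
\[
\mathcal V(0)\le n^{C_1}\Bigl(\mathcal V(1)+\sup_{t\in[0,1]}\nu(f^2q_t)\Bigr).
\]
\end{lemma}

\begin{proof}
Write $\nu_t:=\nu_{t,\omega_t}$. The martingale $\nu_t(f)$ has finite variation. An unrevealed index $j$ is revealed at rate $r_j\nu_t(Y_j)$, and the martingale then jumps by $\Cov_{\nu_t}(f,Y_j)/\nu_t(Y_j)$. Hence
\begin{equation}\label{eq:ode}
\mathcal V'(t)=-\E\sum_{j\in J}r_j\,\frac{\Cov_{\nu_t}(f,Y_j)^2}{\nu_t(Y_j)},
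\end{equation}
with $0/0=0$. By Cauchy--Schwarz, each fraction is at most $\Var_{\nu_t}f$.

Suppose that $(t,\omega_t)$ is centered, and let $\pi=\mu^\theta_{t,\omega_t}$ witness this. Then $\nu_t\le n\pi$ pointwise. We claim that
\begin{equation}\label{eq:logcov}
\nu_t\Bigl[\Bigl(\sum_ja_j\bigl(Y_j-\pi(Y_j)\bigr)\Bigr)^2\Bigr]\le C\|a\|_2^2\log n\qquad\text{for all }a\in\mathbb R^J.
\end{equation}
Assume $\|a\|_2=1$, put $u:=\sqrt{\log n}$, and take $c$ from Lemma~\ref{lem:mgf}. The coordinates with $|a_j|>c/u$ satisfy $\sum|a_j|\le u/c$, so they contribute at most $u/c$ to the inner sum. Let $X$ be the contribution of the other coordinates. Lemma~\ref{lem:mgf} gives
\[
\nu_t(e^{\pm uX})\le ne^{Cu^2}=e^{(C+1)u^2}.
\]
So $\nu_t(|X|>(C+1)u+y)\le2e^{-uy}$ for all $y\ge0$, and \eqref{eq:logcov} follows.

By \eqref{eq:logcov}, the covariance matrix of $(Y_j)$ under $\nu_t$ has norm at most $C\log n$. Therefore
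\[
\sum_j\Cov_{\nu_t}(f,Y_j)^2\le C\log n\,\Var_{\nu_t}f .
\]
Next let $D:=\{j:\nu_t(Y_j)<1/4\}$, and apply \eqref{eq:logcov} with $a=\1_D$. Since $\pi(Y_j)\ge1/2$, we get $(|D|/4)^2\le C|D|\log n$, so $|D|\le C\log n$. Treating $D$ and its complement separately, the sum in \eqref{eq:ode} is at most $C\log n\,\Var_{\nu_t}f$.

If $(t,\omega_t)$ is not centered, the sum is at most $Cn\,\nu_t(f^2)$. Moreover, $\E[\1_{\text{not centered}}\,\nu_t(f^2)]=\nu(f^2q_t)$. Altogether,
\[
\mathcal V'(t)\ge-C\log n\,\mathcal V(t)-Cn\,\nu(f^2q_t),
\]
and Gr\"onwall's inequality gives the lemma.
\end{proof}

\subsection{Flipping small clusters}

\begin{lemma}\label{lem:final}
Fix $K\ge1$, and let $1\le s\le K\log n$. For every $f$,
\[
\mathcal V(1)\le n^{C_K}\cE(f)+\nu(f^2q_1)+\nu(f^2g_s).
\]
\end{lemma}

\begin{proof}
Call $\omega$ \emph{good} if $(1,\omega)$ is centered and every free cluster has fewer than $s$ vertices. The other values of $\omega_1$ contribute at most $\nu(f^2q_1)+\nu(f^2g_s)$ to $\mathcal V(1)$.

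\emph{Extending $f$.} Let $w(\sigma)\propto\exp(\beta\sum_{uv}\sigma_u\sigma_v)$ on $\{\pm1\}^V$, normalized so that $w=\nu$ on $\Omega$. If $N(\sigma)=k+i$ with $i\ge0$, let $F(\sigma)$ be the mean of $f$ after flipping a uniformly random set of $i$ minus spins. If $i<0$, flip $|i|$ plus spins instead. Put
\[
\Psi(\sigma):=\sum_S\bigl(F(\sigma)-F(\sigma^S)\bigr)^2,
\]
where $S$ ranges over connected sets of at most $s$ vertices, and $\sigma^S$ is $\sigma$ flipped on $S$. We claim that
\begin{equation}\label{eq:psi}
\sum_{\sigma:\,|N(\sigma)-k|\le C_0s}w(\sigma)\Psi(\sigma)\le n^{C_K}\cE(f).
\end{equation}

There are at most $ne^{Cs}$ sets $S$. Flip each of them one vertex at a time, in a fixed order. This changes $w$ by a factor of at most $e^{Cs}$. So it suffices to bound the sum of $w(\sigma)(F(\sigma)-F(\sigma'))^2$ over pairs that differ at one vertex and have $|N-k|\le(C_0+1)s$.

Suppose $N(\sigma)=k+i$ and $N(\sigma')=k+i+1$, with $i\ge0$. Let $v$ be the extra minus vertex of $\sigma'$. Choose a uniform $k$-subset of the minus vertices of $\sigma'$. If it contains $v$, replace $v$ by a uniformly random unchosen minus vertex. The result is a uniform $k$-subset of the minus vertices of $\sigma$. Thus the random configurations $x,x'\in\Omega$ defining $F(\sigma)$ and $F(\sigma')$ can be coupled to differ by at most one exchange. Hence $(F(\sigma)-F(\sigma'))^2\le\E[\Gamma(x)\mid\sigma]$. Moreover,
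\[
\sum_{\sigma:\,N(\sigma)=k+i}w(\sigma)\,\E[\Gamma(x)\mid\sigma]\le e^{2\beta\Delta i}\,\frac{\binom{n-k}{i}}{\binom{k+i}{i}}\,\cE(f)\le e^{Ci}\cE(f).
\]
Pairs with $N\le k$ are handled by exchanging the two signs. This proves \eqref{eq:psi}.

\emph{Paths for a good $\omega$.} Call $\sigma$ \emph{compatible} if it is constant on the clusters of $\omega$ and plus on those that are not free. Let $\mathcal S_j$ be the set of compatible configurations with $N=j$. Let $\mathcal S$ be the union of the $\mathcal S_j$ over $|j-k|\le C_0s$. By \eqref{eq:likelihood}, there is $\kappa(\omega)>0$ such that
\begin{equation}\label{eq:joint}
w(\sigma)\Pr(\omega_1=\omega\mid\sigma)=\kappa(\omega)\,e^{hN(\sigma)}\qquad\text{for all compatible }\sigma.
\end{equation}
In particular, $\nu_{1,\omega}$ is uniform on $\mathcal S_k$. The measure $\mu^\theta_{1,\omega}$ gives each element of $\mathcal S_j$ weight $e^{(\theta-h)j}$. Since $(1,\omega)$ is centered, it follows that $|\mathcal S_j|\le ne^{2h_2|j-k|}|\mathcal S_k|$. Hence $|\mathcal S|\le n^{C_K}|\mathcal S_k|$.

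Two configurations $x,y\in\mathcal S_k$ differ on some number $m$ of free clusters, whose signed sizes sum to zero. Flip these clusters in the random order given by Fact~\ref{fact:perm}. This gives a random path $x=x_0,x_1,\dots,x_m=y$ inside $\mathcal S$, and
\[
(f(x)-f(y))^2\le n\sum_{\ell<m}\E\,\Psi(x_\ell).
\]

We count the visits to a given $\sigma\in\mathcal S$ by the encoding argument of \cite{MS04}. If the path from $x$ to $y$ visits $\sigma$, then the coordinatewise product $\tilde\sigma:=xy\sigma$ is compatible and has $N(\tilde\sigma)=2k-N(\sigma)$. So $\tilde\sigma\in\mathcal S$. The pair $(\sigma,\tilde\sigma)$ determines the $m$ clusters. The pair $(x,y)$ is then determined by the set $U$ of clusters already flipped, and the visit has probability at most $C_0m^{C_0}/\binom m{|U|}$. Summing over $U$ and $\tilde\sigma$, the expected number of visits to $\sigma$ by all paths is at most $n^C|\mathcal S|$. Therefore
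\[
\Var_{\nu_{1,\omega}}f\le\frac{n^C|\mathcal S|}{|\mathcal S_k|^2}\sum_{\sigma\in\mathcal S}\Psi(\sigma)\le\frac{n^{C_K}}{|\mathcal S_k|}\sum_{\sigma\in\mathcal S}\Psi(\sigma).
\]
By \eqref{eq:joint}, we have $\Pr(\omega_1=\omega)=\kappa(\omega)e^{hk}|\mathcal S_k|$, and so
\[
\Pr(\omega_1=\omega)\Var_{\nu_{1,\omega}}f\le n^{C_K}\sum_{\sigma:\,|N(\sigma)-k|\le C_0s}w(\sigma)\Pr(\omega_1=\omega\mid\sigma)\,\Psi(\sigma).
\]
Sum over good $\omega$ and apply \eqref{eq:psi}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:poincare}}

\begin{proof}[Proof of Proposition~\ref{prop:poincare}]
We may assume $\nu(f)=0$, so that $\mathcal V(0)=\nu(f^2)$. The constant $C_1$ of Lemma~\ref{lem:decay} depends only on $\Delta,\beta,\eta$. Put $A:=C_1+1$, and take $s$ from Lemma~\ref{lem:clusters}. Lemmas~\ref{lem:decay} and~\ref{lem:final}, followed by Lemmas~\ref{lem:centered} and~\ref{lem:clusters}, give
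\[
\nu(f^2)\le n^{C_1}\bigl(n^{C_A}\cE(f)+3n^{-A}\nu(f^2)\bigr)=n^{C_1+C_A}\cE(f)+\frac3n\,\nu(f^2).
\]
For large $n$, the last term is absorbed into the left side.
\end{proof}

\section{\texorpdfstring{Glauber dynamics when $|h|>h_u$}{Glauber dynamics above the threshold}}\label{sec:glauber}

Without the constraint, no centering is needed.

\begin{proof}[Proof of Theorem~\ref{thm:glauber}]
By symmetry assume $h>h_u$, and set $h_1=h_2=h$ and $\mu=\mu_h$. Constants now depend on $\Delta,\beta,h$. Let $\cE(f):=\sum_v\mu[(f(\sigma)-f(\sigma^{\{v\}}))^2]$. Run the revealing process from $\sigma\sim\mu$, and put $\mathcal V(t):=\E\Var_{\mu_{t,\omega_t}}f$.

Inequality \eqref{eq:block} holds for $\mu$, with single flips in place of exchanges. Taking $U=\Lambda$ gives the conclusion of Lemma~\ref{lem:ensembles} for $\mu$. The proof of Lemma~\ref{lem:clusters} used $\nu$ only through that lemma. So for every fixed $A\ge1$, with $s$ as in Lemma~\ref{lem:clusters},
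\[
\mu(f^2g_s)\le n^{-A}\mu(f^2)+n^{C_A}\cE(f).
\]

Every $\mu_{t,\omega}$ is an $e^{-h}$-model. Equation \eqref{eq:ode} holds with $\mu_{t,\omega_t}$ in place of $\nu_t$. By Lemma~\ref{lem:mgf} and the bound $\mu_{t,\omega}(Y_j)\ge1/2$, it gives $\mathcal V'\ge-C\mathcal V$. Hence $\Var_\mu f\le C\mathcal V(1)$.

Under $\mu_{1,\omega}$, the free clusters have independent spins. If all of them have fewer than $s$ vertices, the Efron--Stein inequality gives $\Var_{\mu_{1,\omega}}f\le\mu_{1,\omega}(\Psi)$. Here $\Psi$ is defined as in Lemma~\ref{lem:final}, with $F=f$. Flipping each connected set one vertex at a time shows that $\mu(\Psi)\le n^{C_A}\cE(f)$. For $f$ of mean zero and $A=1$, we conclude that
\[
\mu(f^2)\le C\bigl(\mu(\Psi)+\mu(f^2g_s)\bigr)\le n^{C}\cE(f)+\frac Cn\,\mu(f^2).
\]
Thus the spectral gap is at least $n^{-C}$ for large $n$. The mixing bound follows as in the proof of Theorem~\ref{thm:kawasaki}.
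\end{proof}

\section*{Statement of AI use}

The proofs and the text of this paper were produced by an AI system.

\begin{thebibliography}{99}\small

\bibitem{AASV} Y.~Alimohammadi, N.~Anari, K.~Shiragur, and T.-D.~Vuong. Fractionally log-concave and sector-stable polynomials: counting planar matchings and more. In \emph{STOC}, 2021.

\bibitem{CHK} V.~H.~Can, R.~van der Hofstad, and T.~Kumagai. Glauber dynamics for Ising models on random regular graphs: cut-off and metastability. \emph{ALEA}, 18, 2021.

\bibitem{CDKP} C.~Carlson, E.~Davies, A.~Kolla, and W.~Perkins. Computational thresholds for the fixed-magnetization Ising model. In \emph{STOC}, 2022.

\bibitem{CZ} X.~Chen and X.~Zhang. A near-linear time sampler for the Ising model with external field. In \emph{SODA}, 2023.

\bibitem{CE} Y.~Chen and R.~Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. In \emph{FOCS}, 2022.

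\bibitem{CLV20} Z.~Chen, K.~Liu, and E.~Vigoda. Rapid mixing of Glauber dynamics up to uniqueness via contraction. In \emph{FOCS}, 2020.

\bibitem{CLV21} Z.~Chen, K.~Liu, and E.~Vigoda. Spectral independence via stability with applications to Holant-type problems. In \emph{FOCS}, 2021.

\bibitem{CC} M.~Chertkov and V.~Y.~Chernyak. Loop series for discrete statistical models on graphs. \emph{J. Stat. Mech.}, 2006.

\bibitem{DP} E.~Davies and W.~Perkins. Approximately counting independent sets of a given size in bounded-degree graphs. \emph{SIAM J. Comput.}, 52, 2023.

\bibitem{DM} B.~Davis and D.~McDonald. An elementary proof of the local central limit theorem. \emph{J. Theoret. Probab.}, 8, 1995.

\bibitem{ES} R.~G.~Edwards and A.~D.~Sokal. Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm. \emph{Phys. Rev. D}, 38, 1988.

\bibitem{FGW} W.~Feng, H.~Guo, and J.~Wang. Swendsen--Wang dynamics for the ferromagnetic Ising model with external fields. \emph{Inform. and Comput.}, 294, 2023.

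\bibitem{FV} S.~Friedli and Y.~Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.

\bibitem{Georgii} H.-O.~Georgii. \emph{Gibbs Measures and Phase Transitions}. De Gruyter, second edition, 2011.

\bibitem{GL} H.~Guo and P.~Lu. Uniqueness, spatial mixing, and approximation for ferromagnetic 2-spin systems. \emph{ACM Trans. Comput. Theory}, 10, 2018.

\bibitem{GPV} M.~Z.~Guo, G.~C.~Papanicolaou, and S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.}, 118, 1988.

\bibitem{HMRW} B.~Huang, S.~Mohanty, A.~Rajaraman, and D.~X.~Wu. Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses. In \emph{STOC}, 2025.

\bibitem{JMPV} V.~Jain, M.~Michelen, H.~T.~Pham, and T.-D.~Vuong. Optimal mixing of the down-up walk on independent sets of a given size. In \emph{FOCS}, 2023.

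\bibitem{JPSS} V.~Jain, W.~Perkins, A.~Sah, and M.~Sawhney. Approximate counting and sampling via local central limit theorems. In \emph{STOC}, 2022.

\bibitem{JS} M.~Jerrum and A.~Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.}, 22, 1993.

\bibitem{KPPY} A.~Kuchukova, M.~Pappik, W.~Perkins, and C.~Yap. Fast and slow mixing of the Kawasaki dynamics on bounded-degree graphs. \emph{Random Structures Algorithms}, 2025.

\bibitem{MS04} B.~Morris and A.~Sinclair. Random walks on truncated cubes and sampling 0-1 knapsack solutions. \emph{SIAM J. Comput.}, 34, 2004.

\bibitem{MS13} E.~Mossel and A.~Sly. Exact thresholds for Ising--Gibbs samplers on general graphs. \emph{Ann. Probab.}, 41, 2013.

\bibitem{NPWW} I.~Narang, W.~Perkins, Y.~Wang, and T.~L.~H.~Wee. Computational thresholds for balanced and fixed-slice independent sets in bipartite graphs. arXiv:2608.02503, 2026.

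\bibitem{Regts} G.~Regts. Absence of zeros implies strong spatial mixing. \emph{Probab. Theory Related Fields}, 186, 2023.

\bibitem{Ruelle} D.~Ruelle. Extension of the Lee--Yang circle theorem. \emph{Phys. Rev. Lett.}, 26, 1971.

\bibitem{SWW} E.~B.~Sudderth, M.~J.~Wainwright, and A.~S.~Willsky. Loop series and Bethe variational bounds in attractive graphical models. In \emph{NIPS}, 2007.

\end{thebibliography}

\end{document}
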